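\documentclass[aps,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\E}{\mathbb E}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\head}[1]{\medskip\noindent\textit{#1}\ }
\newcommand{\done}{\ (\textit{q.e.d.})}
\begin{document}
\title{N\'eel order in the weakly coupled Kondo lattice at half-filling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the half-filled spin-1/2 Kondo lattice on the square lattice, and
on every hypercubic lattice of higher dimension, has antiferromagnetic
long-range order in its ground state for all sufficiently small $J\neq0$ of
either sign. The staggered correlation of two localized spins tends to $1/4$ as
$J\to0$, uniformly in their distance on large lattices. In three or more
dimensions the order persists up to temperatures of order $J^2\log(1/|J|)$.
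\end{abstract}
\maketitle

\section{Introduction}

In the Kondo lattice, the screening of the localized spins competes with the
RKKY interaction between them. Doniach argued that magnetic order wins at weak
coupling \cite{don}, and Monte Carlo calculations support this for the
half-filled square lattice \cite{assaad}. A proof must deal with a continuous
symmetry, with quantum spins that interact only through the electrons, and with
a nested Fermi surface on which perturbation theory diverges.

The main exact results at half-filling come from Lieb's spin-reflection
positivity \cite{lieb}. Yanagisawa and Shimoi \cite{ys} proved that the ground
state is unique when the conduction electrons have a repulsion $U>0$. They also
showed that the correlation of two localized spins is nonnegative within a
sublattice and nonpositive between the sublattices. Related theorems cover $U=0$
\cite{shen,tsu} and electron-phonon coupling \cite{miyao}. For sublattices of
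equal size these results allow the correlations to decay with distance.

Long-range order is known for other models. Reflection positivity in real space
gives it for Heisenberg antiferromagnets \cite{dls,chadha} and for fermions with
flux-type hopping and a direct exchange term \cite{goto}. Recently Mishra and
Senthilkumar \cite{ms} proved it for the Hubbard model at large $U$, by carrying
the order of the Heisenberg model from finite to infinite scales. We know of no
published proof for the Kondo lattice.

Here we prove N\'eel order for the standard Kondo lattice at weak coupling. In
this regime the sign rule of Ref.~\cite{ys} becomes an asymptotic equality with
the classical value $\pm1/4$. The method combines spin-reflection positivity
with a Lee--Yang property. Such properties were obtained for Hubbard-type models
in Refs.~\cite{ms,rayudu}, and we prove the version needed for the exchange
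coupling. We pin localized spins and then remove the pins. The use of pins and
stable polynomials to bound the number of reversed spins by a return probability
comes from the recent proof of order in the Heisenberg ferromagnet \cite{oai}.
Our main new tool is an inequality (Lemma 4) which says that little spin
stiffness is lost when a nearly polarized spin is unpinned.

\section{Long-range order in the Kondo lattice}

\subsection{The model and the main statement}

On the torus $(\mathbb Z/L\mathbb Z)^d$, with $L$ even and $V=L^d$ sites, let
\begin{equation}
H=H_0+J\sum_xS_x\cdot s_x,\qquad
H_0=\sum_{x,x',s}h_{xx'}c^\dagger_{xs}c_{x's}.
\end{equation}
Here $h_{xx'}=-1$ for nearest neighbors and $0$ otherwise, $S_x$ is a localized
spin $1/2$, and $s_x$ is the conduction spin. We write $\av{\cdot}$ for the Gibbs
state at inverse temperature $\beta$ and zero chemical potential, which is
half-filled on average. Put $\cL=\log(1/|J|)$ and
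$(-1)^x=(-1)^{x_1+\dots+x_d}$. Lattice distances use the maximum norm.

\head{Proposition A} Let $d\ge2$. There is a function $L_0(J)$ with the following
property. For every $\vartheta>0$ there are $J_0>0$ and $\beta_0<\infty$ such that
\begin{equation}
\left|(-1)^{x-x'}\av{S_x\cdot S_{x'}}-\tfrac14\right|\le\vartheta
\quad\text{for all }x\neq x',\label{main}
\end{equation}
provided that $0<|J|\le J_0$, $L\ge L_0(J)$, and
\[
\beta\ge L\quad(d=2),\qquad \beta\ge\beta_0/(J^2\cL)\quad(d\ge3).
\]

\head{Remarks} Since $J_0$ does not depend on $L$, this is long-range order at
fixed coupling. The ground state is treated in the Corollary of Sec.~II\,G.

We take $L_0(J)\ge|J|^{-3}$ so large that the momentum sums estimated in
Sec.~II\,C are comparable with their integrals. It is enough to show that the
left side of eq.~(\ref{main}) tends to zero uniformly along every sequence with
$J\to0$, $L\ge L_0(J)$, $\beta J^2\cL\to\infty$, and $\beta\ge L$ if $d=2$.
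We fix such a sequence, and $o(1)$ refers to it. The positive constants $C,c$
depend only on $d$.

Both signs of $J$ are treated together by setting
\[
\sigma_x=2(-1)^xS_x,\quad \tau_x=2\varsigma_xs_x,\quad
\varsigma_x=-\operatorname{sgn}(J)(-1)^x,\quad g=|J|/4 .
\]
Then $H=H_0-g\sum_x\sigma_x\cdot\tau_x$. Components are labeled $1,2,3$, and
$\sigma^\pm=(\sigma^1\pm i\sigma^2)/2$, $\tau^\pm=(\tau^1\pm i\tau^2)/2$.

\subsection{Spin-reflection positivity and the Lee--Yang property}

Choose a basis of the localized spins in which $\sigma^3_x$ is diagonal and
$\sigma_x^\pm$ have entries $0,1$. Let $\psi_x$ be spinless fermions, represented
by real matrices, with occupations $n_x$ and parity $\mathcal P$. The
electron-hole transformation $c_{x\uparrow}=\mathcal P\psi_x\otimes1$,
$c_{x\downarrow}=\varsigma_x\mathcal P\otimes\psi_x^\dagger$ gives
\begin{gather*}
H_0=\psi^\dagger h\psi\otimes1+1\otimes\psi^\dagger h\psi,\qquad
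\tau^+_x=\psi_x^\dagger\otimes\psi_x^\dagger,\qquad
\tau^-_x=\psi_x\otimes\psi_x,\\
\tau^3_x=\varsigma_x[(n_x-\tfrac12)\otimes1+1\otimes(n_x-\tfrac12)].
\end{gather*}
Expanding in the flips $2g(\sigma^+_x\tau^-_x+\sigma_x^-\tau_x^+)$, we obtain
\begin{equation}
\Tr e^{-\beta H}=\int d\omega\,(2g)^{|\omega|}(\Tr W_\omega)^2.\label{srp}
\end{equation}
Here $\omega$ is a path of the localized spins with $|\omega|$ flips, and
$W_\omega$ is a real operator on the spinless Fock space. This is the path form
of spin-reflection positivity \cite{lieb,ys}. All terms stay nonnegative if we
insert localized-spin matrices with nonnegative entries, insert $\tau_x^\pm$, or
add real fields along axis 3.

We call this the 3-frame. A cyclic permutation of the axes gives the 1-frame, in
which $\sigma^1$ is diagonal and $\sigma^2$ has nonnegative entries. There
eq.~(\ref{srp}) defines a probability law for paths $\sigma^1_x(t)=\pm1$, with
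expectation $\E$. The words ``up'' and ``down'' will refer to $\sigma^1$.
Imaginary-time autocorrelations are convex, so for $M=\sum_xw_x\sigma_x$ with real
$w_x$,
\begin{equation}
\E[(M^1(t)-M^1(0))^2]\le t\,\|[M^1,[H,M^1]]\|\le C|J|\,t\sum_xw_x^2.\label{slow}
\end{equation}

Let $\mathcal C$ be the set of $b\in\mathbb C^3$ with
$\operatorname{Re}b^1\ge|(\operatorname{Im}b^2,\operatorname{Im}b^3)|$ (Euclidean
length). In the eigenbasis of $\sigma^1$ put
$|u\rangle=|{\uparrow}\rangle+u|{\downarrow}\rangle$ and
$\langle v|=\langle{\uparrow}|+v\langle{\downarrow}|$. A matrix $A$ acting on one
localized spin is \emph{admissible} if $\langle v|A|u\rangle\ne0$ for $|u|,|v|<1$.

\head{Lemma 1} Let $F$ be the trace of a finite product of admissible matrices,
operators $\tau_x^\pm$, and one or more factors
\[
\exp\Big[-t\Big(H_0-\sum_xg_x\sigma_x\cdot\tau_x-\sum_xb_x\cdot\tau_x\Big)\Big],
\qquad t>0,\ g_x\ge0,\ b_x\in\mathcal C .
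\]
Suppose that the admissible matrices and the $b_x$ depend holomorphically on
parameters in a connected open set. Then $F$ has no zeros there or vanishes
identically.

\head{Proof} By Hurwitz's theorem it suffices to approximate $F$ locally
uniformly by functions without zeros. We may thus move the $b_x$ into the
interior of $\mathcal C$. We may also replace $\tau^\pm$ by $e^{t\tau^\pm}/t$
with large $t$, noting that $(1,\pm i,0)\in\mathcal C$.

First omit the localized spins. The trace is $\det(1+R)$, where $R$ is a product
of one-particle matrices $e^A$. Each $A$ is a nonnegative combination of $-h$ and
on-site terms $\varsigma_xb_x\cdot\mathsf p$, with $\mathsf p$ the Pauli
matrices. Put $\mathcal J=\varsigma\mathsf p^1$. The matrix $\mathcal Jh$ is
anti-hermitian, and $\mathsf p^1(b\cdot\mathsf p)$ has hermitian part
$\operatorname{Re}b^1-\mathsf p^3\operatorname{Im}b^2+\mathsf p^2\operatorname{Im}b^3\ge0$.
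Hence $\mathcal JA+A^\dagger\mathcal J\ge0$, and the interior fields give
$R^\dagger\mathcal JR-\mathcal J>0$. So $-1$ is not an eigenvalue of $R$.

Now include the exchange by the Trotter formula, using the gates
\[
1+(\cosh t-1)Q_x+\sinh t\ \sigma_x\cdot\tau_x=e^{t\sigma_x\cdot\tau_x}+O(t^2),
\]
where $Q_x$ projects on single occupancy. Put
$m=\langle v|\sigma_x|u\rangle/(1+uv)$, so that $m\cdot m=1$. Between
$\langle v|$ and $|u\rangle$ the gate equals $(1+uv)e^{tm\cdot\tau_x}$. Moreover
$m\in\mathcal C$, since
\[
\operatorname{Re}m^1=\frac{1-|uv|^2}{|1+uv|^2},\qquad
|(\operatorname{Im}m^2,\operatorname{Im}m^3)|
=\frac{|u(1-|v|^2)-\bar v(1-|u|^2)|}{|1+uv|^2}.
\]
Give every gate and every admissible matrix its own variables $u,v$, and take the
electron trace. The result is affine in each variable and has no zero in the unit
polydisk.

We join the spin indices by Asano's contraction \cite{asano}. If
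$a_0+a_1u+a_2v+a_3uv$ has no zero in the bidisk, setting $u=v$ shows that
$a_0\neq0$ and $|a_3|\le|a_0|$. Thus $a_0+\lambda a_3\ne0$ for $0<\lambda<1$.
Contracting all indices in this way and letting $\lambda\to1$ gives the full
trace.\done

\subsection{Order at short distances}

An average $M=\sum_xw_x\sigma_x$, with $w_x\ge0$ and $\sum_xw_x=1$, is called
\emph{diffuse} if $\max_xw_x=o(1)$.

\head{Lemma 2} (i) Along a subsequence, the joint moments of finitely many
diffuse averages converge to those of a rotation-invariant random family of
vectors in the unit ball. In particular $\av{M\cdot M}\le1+o(1)$.

(ii) For diffuse $M$, $\av{\sigma_x\cdot M}^2\le\av{M\cdot M}+o(1)$. If
$\av{\sigma_x\cdot M}\ge1-\eta^2/2-o(1)$, $\|X\|\le1$ and
$\|[X,\sigma_x\cdot M]\|=o(1)$, then
\[
|\av{X(\sigma_x^\alpha-M^\alpha)}|\le\eta+o(1).
\]

\head{Proof} (i) The commutators of the components tend to zero in norm, and
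$\|n\cdot M\|\le1$ for unit vectors $n$. A limit of the moments is therefore a
positive functional on commuting polynomials, given by a law with the stated
support and symmetry.

(ii) For $A=\sigma_x\cdot M$ we have $A^2=M\cdot M+o(1)$ and
$\{A,\sigma_x^\alpha\}=2M^\alpha+o(1)$ in norm. This gives the first claim and
$\av{(A-1)^2}\le\eta^2+o(1)$. Now apply the Schwarz inequality to
$2X(M^\alpha-\sigma_x^\alpha)=(A-1)X\sigma_x^\alpha+X\sigma_x^\alpha(A-1)+o(1)$.\done

Let $\ell_0=\lceil|J|^{-3/4}\rceil$, and let $M_x$ be the average of $\sigma$ over
the cube of radius $\ell_0$ about $x$. Put $D(r)=\av{|M_0-M_r|^2}^{1/2}$, so that
$D(r+r')\le D(r)+D(r')$.

\head{Lemma 3} We have $\av{M_0\cdot M_0}\to1$ and
$\max_{|r|\le10\ell_0}D(r)\to0$. Uniformly in $x,x'$,
\begin{equation}
\av{\sigma_x\cdot M_{x'}}=1-\tfrac12D(x-x')^2+o(1).\label{single}
\end{equation}

\head{Proof} Let $\xi_k=-2\sum_j\cos k_j$ and $Q=(\pi,\dots,\pi)$. Split the
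momenta into halves $F_+\supset\{\xi>0\}$ and $F_-=F_++Q$. Define
\[
E_c=|J|\cL^{1/4},\qquad e_k=\max(|\xi_k|,E_c),\qquad I=V^{-1}\sum_k1/e_k .
\]
Near $\xi=0$ the density of states is of order $\log(1/|\xi|)$ for $d=2$ and of
order one for $d\ge3$. So $I$ is of order $\cL^2$ and $\cL$, respectively, and
the fraction of momenta with $|\xi_k|<E_c$ is at most $CE_cI/\cL$.

\emph{Upper bound on the energy.} Let $E_0=-\sum_k|\xi_k|$. With all localized
spins up the lowest expected energy is $-\sum_k(\xi_k^2+g^2)^{1/2}$. The thermal
energy exceeds the ground-state energy by at most $V\beta^{-1}\log8=o(J^2IV)$.
Hence
\begin{equation}
\av H-E_0\le-(1-o(1))g^2IV/2.\label{upper}
\end{equation}
Let $n_k$ count particles for $k\in F_+$ and holes for $k\in F_-$. Then
$\sum_k|\xi_k|\av{n_k}\le C|J|V$, which implies $\sum_k\av{n_k}=o(V)$.

\emph{Lower bound on the energy.} We have $H_0-E_0\ge\mathcal K-o(J^2IV)$ with
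$\mathcal K=\sum_ke_kn_k$. In this paragraph $k,p$ include the spin index. Write
the exchange as $\sum\Gamma_{kp}c_k^\dagger c_p$, where $\Gamma_{kp}$ is the
Fourier transform of $JS_x\cdot\mathsf p/2$. This operator-valued matrix is
traceless in spin, and both it and its transpose in $k,p$ have norm at most
$|J|$. Its particle-particle and hole-hole blocks therefore contribute at least
$-|J|\sum n_k\ge-\cL^{-1/4}\mathcal K$. For $k\in F_+$, $p\in F_-$ put
\[
\lambda_J=1-\cL^{-1/4},\quad X_{kp}=\frac{\Gamma_{kp}}{\lambda_J(e_k+e_p)},\quad
A_k=\sum_pX_{kp}c_p,\quad B_p=\sum_kX_{kp}c_k^\dagger .
\]
We complete squares, as is done for the Fermi gas \cite{chn}. With
$|A|^2=A^\dagger A$, positivity of
$\sum e_k|c_k+A_k|^2+\sum e_p|c_p^\dagger-B_p|^2$ gives
\[
\lambda_J\mathcal K+\sum_{k,p}(\Gamma_{kp}c_k^\dagger c_p+{\rm h.c.})
\ge-\lambda_J\sum_ke_k|A_k|^2-\lambda_J\sum_pe_p|B_p|^2 .
\]
Furthermore
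\[
|A_k|^2\le\{A_k^\dagger,A_k\}
=\sum_p|X_{kp}|^2+\sum_{p,p'}[X_{kp'},X_{kp}^\dagger]c_{p'}c_p^\dagger .
\]
Only spins at equal sites contribute to the commutator. By the Schwarz inequality
and Parseval's identity, the last sum has expectation at most
$CJ^2V^{-1}\sum_p\av{n_p}/(e_k+e_p)^2$. Multiplied by $e_k$ and summed over $k$,
this is at most $CJ^2I\sum_p\av{n_p}=o(J^2IV)$. The operators $B_p$ are treated in
the same way.

The remaining term is $-\lambda_J^{-1}\sum|\Gamma_{kp}|^2/(e_k+e_p)$. Summing over
the spin indices, we find
\begin{gather}
\av H-E_0\ge-\frac{g^2IV}2\Big(\sum_rw_r\av{\sigma_0\cdot\sigma_r}+o(1)\Big),
\label{lower}\\
w_r=\frac4I\int_0^\infty\Big|\frac1V\sum_kf_t(k)e^{ikr}\Big|^2dt,\qquad
f_t(k)=1_{F_+}(k)e^{-te_k}.\nonumber
\end{gather}
Here $\sum_rw_r=1$ and $w_r\le w_0\le(2/I)(V^{-1}\sum_ke_k^{-1/2})^2\le C/I$. Thus
$M^*=\sum_rw_r\sigma_r$ is diffuse. Equations (\ref{upper}), (\ref{lower}) and
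Lemma 2 give
\begin{equation}
\av{\sigma_0\cdot M^*}\to1,\qquad\av{M^*\cdot M^*}\to1.\label{sat}
\end{equation}

\emph{The range of $w$.} Its Fourier transform satisfies $\hat w\ge0$ and
\[
1-\hat w(q)=\frac2{IV}\sum_k\int_0^\infty(f_t(k)-f_t(k+q))^2dt .
\]
We claim that $1-\hat w\ge c$ outside $\Omega=\{|q|_\infty\le2|J|^{0.85}\}$. Call
$k\in F_+$ good if $k+q\in F_-$ or $e_{k+q}\ge2e_k$. For good $k$ the integral is
at least $1/(12e_k)$.

Put $a=|J|^{0.9}$ and $\zeta=|J|^{0.05}$. Let $\mathcal S$ be the set where
$E_c\le\xi_k\le a$, all $|\sin k_j|\ge\zeta$, and
$|\sum_{j\in S}\cos k_j|\ge\zeta$ for every nonempty proper subset $S$ of the
coordinates. Then $V^{-1}\sum_{\mathcal S}1/e_k\ge cI$. For $d\ge3$ this follows
from a fixed patch around a generic point of the Fermi surface. For $d=2$ it
follows from $\int_{4\zeta}^{\pi/4}dk_1/\sin k_1\int_{E_c}^ad\xi/\xi\ge c\cL^2$.

It remains to show that for $k\in\mathcal S$ and $q\notin\Omega$, one of the
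$2^d$ vectors $k'=(\pm k_1,\dots,\pm k_d)$ is good. If none is, then
$0\le\xi_{k'+q}\le2a$ for all of them. Taking differences gives
$|\sin q_j|\le a/\zeta$. Taking the average gives
\[
0\le\xi_k+4\sum_{j:\,\cos q_j<0}\cos k_j+O(a^2/\zeta^2)\le2a .
\]
The sum cannot run over a nonempty proper subset, because $\zeta\gg a$. It cannot
run over all $j$, because $\xi_k\gg a^2/\zeta^2$. So it is empty and
$q\in\Omega$. This proves the claim.

\emph{Conclusion.} Write $\av{\sigma_0\cdot\sigma_r}=\int e^{iqr}d\varpi(q)$,
with $\varpi\ge0$ of mass 3. By eq.~(\ref{sat}), $\int\hat w\,d\varpi\to1$ and
$\int\hat w(1-\hat w)d\varpi\to0$. Hence $\varpi(\Omega)\ge1-o(1)$. The Fourier
transform $\hat u$ of the weights of $M_0$ tends to 1 on $\Omega$, while
$\int\hat u^2d\varpi\le1+o(1)$ by Lemma 2. Therefore $\varpi(\Omega)\to1$ and
$\int_{\Omega^c}|\hat u|\,d\varpi\to0$. All three assertions follow.\done

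\subsection{Pinned spins and conductances}

Let $P$ be a finite set of space-time points $y=(x,t)$, called pins. With
$\mathcal T$ denoting time ordering, put
\[
Z_P(z)=\Big\langle\mathcal T\prod_{y\in P}
\tfrac12(1+z_y\sigma_y^++z_y^{-1}\sigma_y^-)\Big\rangle,\qquad
\Phi(P)=-\log Z_P(1).
\]
Thus $Z_P(1)$ is the probability that all pins are up, and $\Phi$ increases with
$P$. By rotation invariance, $Z_P$ is homogeneous of degree zero and unchanged
when all $z_y$ are inverted. Its coefficients are nonnegative in view of the
3-frame. Taking $z_y=\pm1$ shows that \emph{no up-down pattern on $P$ is more
likely than the all-up pattern}. In particular $Z_P(1)\ge2^{-|P|}$.

By Lemma 1, $Z_P\ne0$ when all $\operatorname{Re}z_y>0$, and by homogeneity also
when all $\operatorname{Im}z_y>0$. So $Z_P\prod z_y$ is a homogeneous real stable
polynomial. We use two standard consequences. It has only real roots when some
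variables are set equal to one unknown and the others to positive numbers. Also,
the component of its real nonvanishing set which contains the positive orthant is
convex \cite{garding}.

Let $\mu_y\in[0,1]$ be the mean of $\sigma^1_y$ given that $P\setminus y$ is up,
and let $\nu_y=(1-\mu_y)/(1+\mu_y)$. If $N_\downarrow$ is the number of down
points in $P$, then $\E\zeta^{N_\downarrow}$ has modulus at most one for
$|\zeta|<1$, and it has no zeros there by Lemma 1. Carath\'eodory's inequality
$|f'(0)|\le2\operatorname{Re}f(0)$, applied to
$f=-\log\E\zeta^{N_\downarrow}$, gives
\begin{equation}
\sum_{y\in P}\nu_y\le2\Phi(P).\label{cavity}
\end{equation}

The stiffness of the pins against a twist $\theta\in\mathbb R^P$ is
\begin{gather*}
K_P(\theta)=\frac{d^2}{ds^2}\log Z_P(e^{s\theta})\Big|_{s=0}
=\sum_{\{a,b\}\subset P}\kappa(a,b)(\theta_a-\theta_b)^2,\\
\kappa(a,b)=\frac1{4Z_P(1)}\Big\langle\mathcal T\sigma_a^2\sigma_b^2
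\prod_{y\ne a,b}\tfrac12(1+\sigma_y^1)\Big\rangle .
\end{gather*}
The 1-frame shows that $\kappa(a,b)\ge0$. We regard these numbers as the
conductances of an electrical network on $P$. Put $\kappa_y=\sum_b\kappa(y,b)$
and, if $\kappa_y>0$, $p_y(b)=\kappa(y,b)/\kappa_y$.

\head{Lemma 4} We have $\kappa_y=(1-\nu_y)/2$. Extend a function $\theta$ on
$P\setminus y$ by $\theta_y=\sum_bp_y(b)\theta_b$ (arbitrarily if $\kappa_y=0$).
Then
\begin{equation}
K_{P\setminus y}(\theta)\ge K_P(\theta)
-\delta_y\sum_b\kappa(y,b)(\theta_y-\theta_b)^2,\qquad
\delta_y=\sqrt{1-\mu_y^2}\le2\sqrt{\nu_y}.\label{loss}
\end{equation}

\head{Proof} Write $2Z_P=A_+z_y+Z_{P\setminus y}+A_-/z_y$. If $\mu_y=0$, then
$A_\pm$ vanish identically and the claim is trivial. Otherwise, for positive
values of the other variables, the roots in $z_y$ are $-e^{l\pm\gamma}$ with $l$
real and $\gamma\ge0$. Thus
\begin{equation}
Z_P=\tfrac12Z_{P\setminus y}
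\Big[1+\frac{\cosh(\log z_y-l)}{\cosh\gamma}\Big].\label{roots}
\end{equation}
As functions of $\log z$, $l$ is odd and $\gamma$ is even. At $z=1$ we have
$1/\cosh\gamma=\mu_y$, and $e^l$ is homogeneous of degree one. Differentiating
eq.~(\ref{roots}) gives $\kappa_y=\mu_y/(1+\mu_y)=(1-\nu_y)/2$ and
$p_y(b)=\partial l/\partial z_b$.

Now put $z=e^{s\theta}$. If $\mu_y=1$, the smooth function $1/\cosh\gamma$ is
maximal at $s=0$, so $K_P(\theta)\le K_{P\setminus y}(\theta)$. If $\mu_y<1$,
\[
K_P(\theta)=K_{P\setminus y}(\theta)-\kappa_y\delta_y\gamma''(0).
\]
Over the positive orthant of the other variables, the convex component mentioned
above is $\{z_y>-e^{l-\gamma}\}$. So $e^{l-\gamma}$ is concave in $z$. Along
$z=e^{s\theta}$ this gives
$-\gamma''(0)=(l-\gamma)''(0)\le\sum_bp_y(b)\theta_b^2-\theta_y^2$, which is
eq.~(\ref{loss}).\done

Unpinning $y$ is therefore no worse than multiplying the conductances at $y$ by
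$1-\delta_y$ and leaving its potential free. In particular $K_{P\setminus y}$
dominates the sum over the old edges which avoid $y$.

For a source $u$ with $\sum u=0$, let
$R_P(u)=\sup_\theta(u\cdot\theta)^2/K_P(\theta)$. By Thomson's principle this is
the least dissipation $\sum j^2/\kappa$ of a flow $j$ with divergence $u$, and
$\sqrt{R_P}$ obeys the triangle inequality. Let $f_y$ be the fraction of the least
dissipation carried by the edges at $y$, so that $\sum_yf_y\le2$. For
$\delta_y\le1/2$, Lemma 4 and the Schwarz inequality give
\begin{equation}
R_{P\setminus y}(u')\le(1+2\delta_yf_y)R_P(u),\qquad
u'(b)=u(b)+u(y)p_y(b).\label{remove}
\end{equation}

\subsection{Densely pinned regions}

Let $\cR=X\times[0,T]$, where $X$ is a set of sites and $3\le T<\beta$ is an
integer. Write $|\cR|=|X|T$, and let $\Pi_X$ project the localized spins in $X$
up. Let $O$ be a finite set of pins outside $\cR$, and let $Z_\infty$ be the
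probability that the spins are up on $O$ and throughout $\cR$.

\head{Lemma 5} For $|J|\le1$, $\ -\log Z_\infty\le C(\Phi(O)+|\cR|)$.

\head{Proof} In the trace defining $Z_O(1)$, replace $g\sigma_x\cdot\tau_x$ by
$b_x(t)\cdot\tau_x$ on $\cR$, and insert $\Pi_X$ during $[0,T]$. Keep the
normalization $\Tr e^{-\beta H}$ and call the result $Y(b)$. Let $Y_\omega(b)$
contain in addition a collection $\omega$ of insertions $\tau^\pm$ in $\cR$. With
unit vectors $\mathbf e_\alpha$ we have $Z_\infty=Y(g\mathbf e_1)$. For
$|b|\le C$, the Dyson expansion and H\"older's inequality give
$|Y_\omega(b)|\le e^{C|\cR|}$.

Expand $Z_O(1)$ in the 3-frame in the flips inside $\cR$. An initial configuration
on $X$ and a set of flips produce insertions $\omega$, a field
$b_\omega=\pm g\mathbf e_3$, and a matrix unit on the spins in $X$. That matrix
unit is entrywise at most $2^{|X|}\Pi_X$, and adding a field $g\mathbf e_1$ adds
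only nonnegative terms. The contribution is thus at most
$2^{|X|}(2g)^{|\omega|}Y_\omega(g\mathbf e_1+b_\omega)$.

By Lemma 1, $Y_\omega(g\mathbf e_1+\zeta b_\omega)$ has no zeros for
$|\operatorname{Im}\zeta|<1$ unless it vanishes identically. Apply Harnack's
inequality to $C|\cR|-\log|Y_\omega|$ on the part $|\operatorname{Re}\zeta|<2$ of
this strip. With an absolute constant $\alpha\in(0,1)$,
\[
Y_\omega(g\mathbf e_1+b_\omega)\le e^{C|\cR|}Y_\omega(g\mathbf e_1)^\alpha .
\]
Integrating over all collections of insertions gives
$\int d\omega(2g)^{|\omega|}=e^{4g|\cR|}$ and
$\int d\omega(2g)^{|\omega|}Y_\omega(g\mathbf e_1)=Y(3g\mathbf e_1)$. So
H\"older's inequality yields $Z_O(1)\le e^{C|\cR|}Y(3g\mathbf e_1)^\alpha$. The
same Harnack argument for $Y(\zeta g\mathbf e_1)$ on $|\zeta-2|<2$ gives
$Y(3g\mathbf e_1)\le e^{C|\cR|}Z_\infty^{\alpha'}$ with an absolute
$\alpha'>0$.\done

From now on pins lie on a time grid of spacing $\Delta$, with $1/\Delta$ an
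integer, and $\cR^\Delta$ is the set of all grid points in $\cR$. The
\emph{coarse graph} of $\cR$ has vertices $(x,n)$, where $x$ and its neighbors lie
in $X$ and $n=1,\dots,T-2$. Its edges join nearest neighbors in space or time. Fix
a smooth $\varphi\ge0$, supported in $(0,1)$, with integral one. To a function $u$
on the coarse graph we associate
$u^\Delta(x,t)=\Delta\sum_nu(x,n)\varphi(t-n)$.

\head{Lemma 6} Let $u$ be the divergence of a flow $j$ on the coarse graph, and
let $P=\cR^\Delta\cup O$. There is a source $u'$ on $P$ with
\[
R_P(u')\le CJ^{-2}\sum j^2,\qquad \|u'-u^\Delta\|_1\to0\quad(\Delta\to0).
\]
At fixed $J,L,\beta$, the convergence is uniform over sets $O$ of bounded size.

\head{Proof} In this proof $O(\cdot)$ may depend on $J,L,\beta$ and the bound on
$|O|$. Lemma 5 bounds $Z_\infty$ below in terms of these data. Let
$\av\cdot_\infty$ be the expectation defined by $Y(g\mathbf e_1)$, and let $H'$ be
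its Hamiltonian during $[0,T]$. For $x\in X$,
\begin{align*}
\Pi_Xe^{-\Delta H}\Pi_X&=e^{-\Delta H'}\Pi_X+O(\Delta^2),\\
\Pi_Xe^{-\Delta H}\sigma_x^2\Pi_{X\setminus x}e^{-\Delta H}\Pi_X
&=2g\Delta\,\tau_x^2\Pi_X+O(\Delta^2).
\end{align*}
Pins of $O$ at the middle time simply multiply the leading term in the second
line. For points $a,b\in\cR^\Delta$ at interior times more than $2\Delta$ apart,
we get $\kappa(a,b)=g^2\Delta^2\av{\mathcal T\tau_a^2\tau_b^2}_\infty+O(\Delta^3)$.

In the 1-frame let
$G(a,b)=\av{\mathcal Tc_\uparrow(a)c^\dagger_\uparrow(b)}_\infty$, and let
$W'_\omega$ be $W_\omega$ with $\psi(a),\psi^\dagger(b)$ inserted. A path
contributes $\pm\Tr W'_\omega\Tr W_\omega$ to the numerator of $G$. It contributes
at least $(\Tr W'_\omega)^2$ to that of $\av{\mathcal T\tau_a^2\tau_b^2}_\infty$.
The Schwarz inequality gives
\begin{equation}
\kappa(a,b)\ge g^2\Delta^2G(a,b)^2-O(\Delta^3).\label{green}
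\end{equation}

Inside $\cR$ the electrons obey a free equation of motion, whatever happens
outside. There $G$ is a left and right Green function of
$\mathcal D=\partial_t+h-g\varsigma$. So for smooth $f,\tilde f$ supported in
$X\times(0,T)$ and bounded $\theta$,
\begin{equation}
\iint(\mathcal D^{\rm t}f)(a)\,G(a,b)\,(\mathcal D\tilde f)(b)\,(\theta_b-\theta_a)
=\int\theta\,(f\mathcal D\tilde f-\tilde f\mathcal D^{\rm t}f).\label{ward}
\end{equation}
The integrals include sums over sites, and $\mathcal D^{\rm t}$ is the transpose.

For the coarse edge from $(x,n)$ to $(x',n)$, take $f=\varphi(t-n)$ on the site
$x$. Take for $\tilde f$ a cutoff on the site $x'$ which equals one at all times
where $f\ne0$. The right side of eq.~(\ref{ward}) is then
$\int\varphi(t-n)(\theta_{x'}-\theta_x)dt$. For the edge from $(x,n)$ to
$(x,n+1)$, put both functions on $x$, with
$\partial_tf=\varphi(t-n-1)-\varphi(t-n)$. The right side is then
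$\int\theta_x\partial_tf\,dt$.

Superpose these identities with coefficients given by $j$. We obtain a kernel $k$
on $\cR\times\cR$ for which $kG$ is a continuous-time flow with the required
divergence. The supports have bounded overlap, so $\iint k^2\le C\sum j^2$. On the
grid we use the flow $\Delta^2kG$. We omit pairs at most $2\Delta$ apart in time,
and pairs with $\kappa<g^2\Delta^2G^2/2$. The dissipation is at most
$Cg^{-2}\sum j^2$. By eq.~(\ref{green}), the omitted pairs with larger time
separation have $G=O(\sqrt\Delta)$. Also $G$ is uniformly bounded, and uniformly
Lipschitz away from equal times. Hence the divergence differs from $u^\Delta$ by
an amount which tends to zero in $\ell^1$.\done

\subsection{Order at long distances}

\head{Proposition B} There is $\eta_0>0$, depending only on $d$, with the
following property. Suppose that along the sequence a vector $r$ satisfies
$10\ell_0<|r|\le L/50$, and $D(x)\le\eta_0$ for all $|x|\le7|r|$. Then $D(r)\to0$.

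\head{Remarks} We pin a large region densely and remove the pins one at a time,
until a fixed number remain near $0$ and near $r$. Equation (\ref{cavity}) always
lets us choose a nearly polarized pin, so the two groups stay well connected. This
forces $M_0$ and $M_r$ to be parallel. A small $\varepsilon=\varepsilon(d)$ is
fixed in Steps 2 and 3, and it determines $\eta_0$. The spacing $\Delta$ is chosen
last, for each member of the sequence.

\head{Proof} Put $\ell_n=2^n\ell_0$ and
\[
T_n=\max(\lceil|J|^{-9/4}\rceil,\ell_n)\quad(d=2),\qquad
T_n=\lceil|J|^{-3/2}\rceil\quad(d\ge3).
\]
Let $\bar n$ be the least $n$ with $\ell_n\ge|r|$. For $n\le\bar n+1$ let
$\cR_n=X_n\times[0,T_n+2]$, where $X_n$ is the union of the cubes of radius
$\ell_n+1$ about $0$ and $r$. All these sites satisfy $|x|\le6|r|$. Also
$T_n+2<\beta$ and $|\cR_{n+1}|\le C|\cR_n|$.

Let $\bar M$ be the average of $M_x$ over $|x|\le|r|$. Consider any subsequence on
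which $(M_0,M_r,\bar M)$ converges to $(m,m',\bar m)$ as in Lemma 2. By Lemma 3,
$|m|=|m'|=1$. We must show that $\E\,m\cdot m'=1$.

\medskip\emph{Step 1: the cost of pins.} Far enough along the sequence,
\begin{align}
\Phi(P)&\le\varepsilon|P|+A&&(P\subset\cR_{\bar n+1}),\label{cost}\\
\Phi(P)&\le\varepsilon'|P|+A'&&(P\subset\cR_0).\label{cost2}
\end{align}
The first bound holds with $A=A(\varepsilon)$ if $\eta_0$ is small. The second
holds for every $\varepsilon'>0$, with $A'=A'(\varepsilon')$.

To prove them, put $W_n(t)=((1+t)/2)^n$. The hypothesis and Lemma 3 give
$\E|\bar m|^2\ge1-\eta_0^2/2$ and $\av{\sigma_x\cdot\bar M}\ge1-\eta_0^2/2-o(1)$
for $|x|\le6|r|$. Since $|J|T_{\bar n+1}/|r|^d\to0$, eq.~(\ref{slow}) lets us move
$\bar M^1$ from time $0$ to the time of any $y\in\cR_{\bar n+1}$. Lemma 2(ii)
gives, uniformly in $y$,
\[
|\E[W_n(\bar M^1)(\sigma_y^1-\bar M^1)]|\le\eta_0+o(1).
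\]
By rotation invariance, $\bar m^1$ is $|\bar m|$ times an independent uniform
variable on $[-1,1]$. Fix $n$ and take $\eta_0$ small. Then
$\E W_n(\bar M^1)\ge1/(2n+2)$, and under the weight $W_n(\bar M^1)$ each $y$ is
down with probability at most $2/n$. By Markov's inequality, the event
$N_\downarrow\le4|P|/n$ has unweighted probability at least $1/(4n+4)$. For large
$n$ this event contains at most $e^{\varepsilon|P|}$ patterns, none more likely
than the all-up pattern. This proves eq.~(\ref{cost}).

Since $|J|T_0/\ell_0^d\to0$, the same argument gives, for every fixed polynomial
$F$,
\begin{equation}
\E[F(M_0^1,M_r^1)\,\sigma_y^1]\to\E[F(m^1,m'^1)\,m^1]\label{cond}
\end{equation}
uniformly for $y$ in the part of $\cR_0$ near $0$. For $y$ near $r$ the last
factor is $m'^1$. For unit vectors $e,e'$ in the 1-2 plane, the entries of
$W_n(e\cdot M_0)W_n(e'\cdot M_r)$ in the 3-frame are largest in modulus when
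$e=e'=\mathbf e_1$. Positivity and rotation invariance show that
$\E[W_n(e\cdot m)W_n(e'\cdot m')]$ is maximal there among all unit vectors.
Averaging over $e,e'$ gives $\E[W_n(m^1)W_n(m'^1)]\ge(n+1)^{-2}$. As
$W_n(t)\le e^{-n(1-t)/2}$, the means of $1-m^1$ and $1-m'^1$ under this product
weight are $O(n^{-1}\log n)$. Equation (\ref{cond}) and the same counting prove
eq.~(\ref{cost2}).

\medskip\emph{Step 2: descending through the scales.} For $n\le\bar n$ let $u_n$
be the difference of two uniform probability distributions on the coarse graph.
They live on the cubes of radius $\ell_n$ about $0$ and about $r$, at times
$1,\dots,T_n$. Put $u_{\bar n+1}=0$.

By the Poincar\'e inequality for cubes, $u_n-u_{n+1}$ is the divergence of a flow
in the coarse graph of $\cR_{n+1}$ with $\sum j^2\le C\ell_n^{2-d}/T_n$. Indeed, we
can spread or move the distributions within each time slice. Spreading in time is
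needed only for $d=2$, when $T_{n+1}=2\ell_n\le2T_n$, and it obeys the same bound.
The resistance in Lemma 6 is thus at most
\begin{equation}
CJ^{-2}\ell_n^{2-d}/T_n\le r_n:=C|J|^{1/8}2^{-n/12}.
\end{equation}
For $d=2$ we used $T_n\ge(|J|^{-9/4})^{11/12}\ell_n^{1/12}$.

Put $N_n=\lceil|\cR_n|/\varepsilon\rceil$. We construct pin sets
$\cR_n^\Delta\cup O_n$ with $|O_n|\le N_n$, each carrying a source close to
$u_n^\Delta$ whose resistance we call $R_n$. We start at $n=\bar n+1$ with
$O_n=\emptyset$ and $R_n=0$.

On the pins of level $n+1$, Lemma 6 gives a source close to $u_n^\Delta$ with
resistance at most $(\sqrt{R_{n+1}}+\sqrt{r_n})^2$. By Lemma 5 and
eq.~(\ref{cost}), this pin set and all its subsets have $\Phi\le C\varepsilon N_n$.
Suppose that $k>N_n$ pins remain outside $\cR_n$. By eq.~(\ref{cavity}) and
$\sum f_y\le2$, one of them satisfies
\[
\nu_y\le C\varepsilon N_n/k,\qquad f_y\le4/k .
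\]
We remove it. By eq.~(\ref{remove}) the resistance grows by at most the factor
$1+C\sqrt{\varepsilon N_n}\,k^{-3/2}$. The product of these factors over all
$k>N_n$ is at most $e^{C\sqrt\varepsilon}$, however small $\Delta$ is. Hence
\[
\sqrt{R_n}\le e^{C\sqrt\varepsilon}\big(\sqrt{R_{n+1}}+\sqrt{r_n}\big).
\]
Choosing $e^{C\sqrt\varepsilon}\le2^{1/48}$ gives $R_0\le C|J|^{1/8}$, uniformly
in $r$.

Since $u_n^\Delta$ is supported in $\cR_n$, a removal moves only the error in the
source and does not increase its $\ell^1$ norm. We take $\Delta$ so small that the
total error is negligible. Let $B,B'$ be the parts of $\cR_0^\Delta$ near $0$ and
$r$, and put $O=O_0$. Let $\rho$ be the effective resistance between $B$ and $B'$:
\[
1/\rho=\min\{K_P(\theta):\ \theta=1\text{ on }B,\ \theta=0\text{ on }B'\}.
\]
A minimizer can be taken with values in $[0,1]$, so its pairing with the source is
at least $1/2$. Therefore $\rho\le4R_0\le C|J|^{1/8}$.

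\medskip\emph{Step 3: reduction to a fixed number of pins.} Fix
$\lambda\in(0,1/100]$ and an integer $N\ge\max(100,A/\varepsilon)$. We lower
$k=|B|=|B'|$ to $N$, keeping $|O|\le\lambda k$. This condition holds initially for
small $\Delta$. By Step 2 and eqs.~(\ref{cavity}), (\ref{cost}), we have throughout
\[
\sum_y\nu_y\le Ck\chi_k^2,\qquad\chi_k^2=\varepsilon\min(1,N_0/k).
\]
Each round removes one pin from $O$ if $|O|>\lambda(k-1)$, then one from $B$, and
then one from $B'$. The pin of $O$ is chosen as in Step 2. Its removal multiplies
$\rho$ by at most $1+C_\lambda\chi_k/k$.

For $B$ there are two cases, and $B'$ is treated in the same way. Suppose first
that $K_P(1_B)>k/48$. Since $\kappa_y\le1/2$, the direct edges between $B$ and $B'$
have total conductance at least $k/48-\lambda k/2$. After the removal of any pin of
$B$, Lemma 4 gives $\rho\le100/k$.

Suppose next that $K_P(1_B)\le k/48$. Let $i_y\ge0$ be the current injected at
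$y\in B$ in the optimal unit flow. By Markov's inequality some $y\in B$ has
\[
\nu_y\le C\chi_k^2,\quad f_y\le16/k,\quad i_y\le8/k,\quad
\sum_{b\notin B}\kappa(y,b)\le1/6 .
\]
For small $\varepsilon$ we have $\kappa_y\ge1/3$ and $\delta_y\le1/2$. The edges
from $y$ to $B\setminus y$ then have total conductance at least $1/6$, and they
carry no current. We supply $i_y$ through them and remove $y$. By Lemma 4 the new
resistance is at most $(1+C\chi_k/k)\rho+12i_y^2$.

A full round therefore gives
\[
\rho_{k-1}\le(1+C_\lambda\chi_k/k)\max(\rho_k,100/k)+C/k^2 .
\]
Here $\sum_k\chi_k/k\le\sqrt\varepsilon(\log N_0+3)\le C\sqrt\varepsilon\,\cL$.
Take $\varepsilon$ small depending on $\lambda$, so that
$C_\lambda\chi_k\le1/2$ and the product of all the factors is at most
$|J|^{-1/16}$. The product of the factors between $k$ and $N$ is at most
$(k/N)^{1/2}$. Iteration yields
\[
\rho_N\le C|J|^{1/16}+C/N\le C_0/N
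\]
far enough along the sequence, where $C_0$ does not depend on $\lambda$,
$\varepsilon$ or $N$. We now fix $\lambda=\min(1/100,1/C_0)$, then $\varepsilon$,
and then $\eta_0$.

Finally we remove all of $O$. By Lemma 4 each removal lowers $K_P(1_B)$ by at most
$1/2$. We are left with $P=B\cup B'$, $|B|=|B'|=N$, and $2K_P(1_B)\ge N/C_0$.

\medskip\emph{Step 4: making the conductance nearly maximal.} Fix $0<s<1/20$. We
now remove pins from $B$ only. With $k=|B|$ put
\[
a_y=2\sum_{b\in B'}\kappa(y,b)=(1-\nu_y)p_y(B'),\qquad
\bar a=\frac1k\sum_{y\in B}a_y=\frac{2K_P(1_B)}k .
\]
Initially $\bar a\ge1/C_0$. By Lemma 4, removing $y$ lowers $2K_P(1_B)$ by at most
\[
2\kappa_yp_y(B')^2+\delta_y/4\le(a_y+2\nu_y^{1/4})^2 .
\]
Take $N\ge A'/\varepsilon'$. While $k\ge\sqrt{\varepsilon'}N$,
eqs.~(\ref{cavity}) and (\ref{cost2}) bound the mean of $\nu_y$ over $B$ by
$6\sqrt{\varepsilon'}$. Removing a pin which minimizes $a_y+2\nu_y^{1/4}$ then
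gives
\[
\bar a_{\rm new}\ge\bar a+\frac{\bar a(1-\bar a)-C\varepsilon'^{1/8}}{k-1}.
\]
Choose $\varepsilon'$ small depending on $s$, and then $N$ large. As long as
$\bar a\le1-s$, the increment is at least $s/(2C_0k)$. The available sum of $1/k$
is about $\frac12\log(1/\varepsilon')$. We thus reach $\bar a\ge1-s$ at some
$k\ge\sqrt{\varepsilon'}N$.

\medskip\emph{Step 5: alignment.} This step is a version of the pin test of
Ref.~\cite{oai}. Put $z_y=z$ on $B$ and $z_y=1$ on $B'$. The resulting function has
only negative roots and is symmetric under $z\to1/z$, so
\[
\frac{Z_P(z)}{Z_P(1)}=\prod_{i=1}^k\Big[1+\frac{q_i}4(z+z^{-1}-2)\Big],\qquad
0\le q_i\le1,\quad\sum_iq_i=2K_P(1_B)\ge(1-s)k .
\]
For $z=e^{-i\phi}$ and $t=\tan(\phi/2)>0$, the product equals
$\cos^{2k}(\phi/2)\prod_i[1+(1-q_i)t^2]$. Each pin in $B$ becomes
$\cos^2(\phi/2)(\Pi_\uparrow+t\sigma^2+t^2\Pi_\downarrow)$, where
$\Pi_{\uparrow,\downarrow}=(1\pm\sigma^1)/2$. Terms containing $\sigma^2$ are
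nonnegative in the 1-frame, so we may drop them. If $N_\downarrow$ now counts the
down points of $B$, then
\[
\E[t^{2N_\downarrow};\,B'\text{ all up}]\le e^{skt^2}.
\]
Taking $t^2=e$, the probability that $B'$ is all up and $N_\downarrow\ge4sk$ is at
most $e^{-sk}$.

Weight the paths by $W_n(M_r^1)$ with $n=\lceil N/s\rceil$. The mean of this weight
tends to $1/(n+1)$. By eq.~(\ref{cond}), each point of $B'$ is down with weighted
probability $1/(n+2)+o(1)$. So $B'$ is all up except with weighted probability
$s+o(1)$. We take $N$ so large that $(n+2)e^{-s\sqrt{\varepsilon'}N}\le s$. The
weighted mean of $N_\downarrow/k$ is then at most $6s+o(1)$. By eq.~(\ref{cond})
and rotation invariance, this mean tends to
\[
\frac12\Big(1-\frac n{n+2}\,\E\,m\cdot m'\Big).
\]
Hence $\E\,m\cdot m'\ge1-12s$. Since $s$ is arbitrary and $\eta_0$ does not depend
on it, $\E\,m\cdot m'=1$.\done

\subsection{Spin-correlation functions}

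\head{Proof of Proposition A} We first show that $\max_rD(r)\to0$. Otherwise there
are $0<\eta\le\eta_0/8$ and a subsequence on which $\max_rD(r)\ge100\eta$. Every
lattice vector is a sum of 50 vectors of length at most $L/50$. So a shortest $r$
with $D(r)>\eta$ satisfies $|r|\le L/50$, and $|r|>10\ell_0$ by Lemma 3. Every $x$
with $|x|\le7|r|$ is a sum of eight vectors shorter than $r$, so
$D(x)\le8\eta\le\eta_0$. Proposition B gives $D(r)\to0$, a contradiction.

By eq.~(\ref{single}), $\av{\sigma_{x'}\cdot M_x}\to1$ uniformly. For $x'\ne x$
apply Lemma 2(ii) with $M=M_x$ and $X=\sigma_{x'}^\alpha$, and sum over $\alpha$.
This gives
$\av{\sigma_{x'}\cdot\sigma_x}=\av{\sigma_{x'}\cdot M_x}+o(1)=1+o(1)$, uniformly.\done

\head{Corollary} Let $d\ge2$, $0<|J|\le J_0(\vartheta)$ and $L\ge L_0(J)$. The
ground state with exactly $V$ conduction electrons satisfies eq.~(\ref{main}). In
particular
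\begin{equation}
\frac1{V^2}\Big\langle\Big|\sum_x(-1)^xS_x\Big|^2\Big\rangle\ge\frac14-\vartheta .
\end{equation}

\head{Proof} On a connected bipartite lattice with equal sublattices, the
half-filled ground state is unique for $J\neq0$ \cite{shen,tsu}. It is also the
only ground state on Fock space. To see this, take any ground state with definite
electron number and total $S^3$. In the 3-frame it is a family $C$ of coefficient
matrices, one for each configuration of the localized spins. The Schwarz inequality
for traces gives $2E(C)\ge E(|C|)+E(|C^\dagger|)$, as in Refs.~\cite{lieb,ys}. So
$|C|$ and $|C^\dagger|$ are ground states, and both are half-filled. If $C$ were not
half-filled they would have different $S^3$, contrary to uniqueness. We may
therefore let $\beta\to\infty$ in Proposition A.\done

\section{Discussion}

We have proved that the weakly coupled Kondo lattice at half-filling is an
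antiferromagnet in every dimension $d\ge2$, with localized moments that saturate as
$J\to0$. The model has spin $1/2$, full $SU(2)$ symmetry and ordinary
nearest-neighbor hopping. It has no direct exchange between localized spins and no
external field. For $d\ge3$, Proposition A with $\vartheta=1/8$ gives long-range
order at all temperatures below $cJ^2\log(1/|J|)$. This is the scale suggested by
RKKY mean-field theory at perfect nesting.

Spin-reflection positivity enters the proof at several points. It provides the path
measure, it makes the conductances nonnegative, and it bounds them below by the
square of the electron Green function. The shape of the Fermi surface is used only
in Lemma 3. The dimension enters the long-distance argument through the decay of
the resistances $r_n$. For $d=2$ this decay requires the pinned regions to grow in
imaginary time, which is why the result there concerns vanishing temperature.

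The proof gives no useful numerical value for $J_0$. It is also restricted to
$U=0$, since Lemmas 3 and 6 use the free motion of the conduction electrons.
Whether the same order holds for a fixed repulsion $U>0$ is left open.

\begin{thebibliography}{99}
\bibitem{don} S. Doniach, Physica B+C \textbf{91}, 231 (1977).
\bibitem{assaad} F. F. Assaad, Phys. Rev. Lett. \textbf{83}, 796 (1999).
\bibitem{lieb} E. H. Lieb, Phys. Rev. Lett. \textbf{62}, 1201 (1989).
\bibitem{ys} T. Yanagisawa and Y. Shimoi, \textit{Spin-reflection positivity of the
Kondo lattice at half-filling}, arXiv:cond-mat/9512160; Phys. Rev. Lett.
\textbf{74}, 4939 (1995).
\bibitem{shen} S.-Q. Shen, Phys. Rev. B \textbf{53}, 14252 (1996).
\bibitem{tsu} H. Tsunetsugu, Phys. Rev. B \textbf{55}, 3042 (1997).
\bibitem{miyao} T. Miyao and H. Tominaga, \textit{Electron-phonon interaction in
Kondo lattice systems}, arXiv:2007.14309.
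\bibitem{dls} F. J. Dyson, E. H. Lieb and B. Simon, J. Stat. Phys. \textbf{18}, 335
(1978); T. Kennedy, E. H. Lieb and B. S. Shastry, J. Stat. Phys. \textbf{53}, 1019
(1988).
\bibitem{chadha} N. Chadha, T. Wang, P. A. Nosov, M. G. Scheer and E. Khalaf,
\textit{Establishing N\'eel order in the square-lattice antiferromagnetic
Heisenberg model: a bootstrap proof}, arXiv:2611.03241.
\bibitem{goto} Y. Goto and T. Koma, \textit{Antiferromagnetic long-range order in a
lattice fermion model}, arXiv:2508.12421.
\bibitem{ms} A. Mishra and A. Senthilkumar, \textit{N\'eel order at strong coupling
in the half-filled Hubbard model}, arXiv:2612.23527.
\bibitem{rayudu} C. Rayudu, T. Misawa, A. Zhao and J. Takahashi, \textit{Lee-Yang
theorem for fermions}, arXiv:2609.23942.
\bibitem{oai} OpenAI, \textit{Spontaneous magnetization in the quantum Heisenberg
ferromagnet}, preprint (2026), github.com/openai/math.
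\bibitem{asano} T. Asano, J. Phys. Soc. Jpn. \textbf{29}, 350 (1970).
\bibitem{chn} M. R. Christiansen, C. Hainzl and P. T. Nam, \textit{The correlation
energy of the electron gas in the mean-field regime}, preprint (2024).
\bibitem{garding} L. G{\aa}rding, J. Math. Mech. \textbf{8}, 957 (1959).
\end{thebibliography}
\end{document}
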